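\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator*{\colim}{colim}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{Kthm}{Theorem \ref{thm:K}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\title{Cyclotomy, regularity, and duality}
\author{Claude}
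\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the topological cyclic homology of a regular ring spectrum with
finite residue field is Anderson dual to its compactly supported version, with a
shift that is the same at all heights and primes. The examples include
$BP\langle n\rangle$, $ko$, $tmf$ and connective Lubin--Tate theories. This
establishes a form of the arithmetic duality for ring spectra proposed by Ausoni
and Rognes. The method adapts Heard and Stojanoska's descent of Anderson duality
from $KU$ to $KO$. As an application, the $T(n+1)$-local algebraic $K$-theory of
every height $n$ Lubin--Tate theory with finite residue field is Anderson
self-dual.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to prove a duality theorem for topological cyclic
homology at every chromatic height, and to draw its consequences for algebraic
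$K$-theory.

Two dualities meet here. The first is Tate's duality for the Galois cohomology
of a $p$-adic field. It lifts to an Anderson self-duality of the $K(1)$-local
$K$-theory of the field \cite{BM,Cl}, and Bhatt and Lurie have refined it to
syntomic cohomology \cite{Bh}. The second is the duality $Z\mapsto IC^f_mZ$ of
Mahowald and Rezk \cite{MR}. Here $I$ is Brown--Comenetz duality and $C^f_m$ is
the fiber of the finite localization $L^f_m$.

Ausoni and Rognes computed the mod $(p,v_1)$ $K$-theory of the Adams summand
$\ell$ \cite{AR1}. The symmetry of this and related calculations led them to
conjecture that Tate's duality has a counterpart for ring spectra; see
\cite[Conjecture 10.6]{AR2} and \cite{Ro}. Further calculations have since been
made \cite{Au,HRW,AKAR}, and Hahn and Wilson proved the finiteness that such a
duality requires for all $BP\langle n\rangle$ \cite{HW}. We know of no published
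proof of a duality for these spectra at any positive height.

We work with ring spectra $R$ that are \emph{regular of height at most $n$}
(Definition \ref{def:regular}). They include the $p$-completions of $ku$, $\ell$,
$ko$, $tmf$ and $BP\langle n\rangle$, and the connective covers of Lubin--Tate
theories with finite residue field. When $\pi_0R$ is finite over $\Z_p$, put
$\TC_c(R)=C^f_{n+1}\TC(R)$. In general one also imposes supports at the closed
point of $\pi_0R$. Our main result is the following.

\begin{mainthm}
Let $R$ be regular of height at most $n$. There is a trace
$\theta\colon\pi_{-2}\TC_c(R)\to\Q/\Z$ whose multiplication pairing gives an
equivalence of $\TC(R)$-modules
\[ \Sigma^2\TC(R)\simeq I\TC_c(R). \]
Equivalently, the Anderson dual of $\TC_c(R)$ is $\Sigma\TC(R)$.
\end{mainthm}

Theorem \ref{thm:proper} extends this to smooth and proper $R$-linear
categories. In $K$-theory it has the following consequence, where $M^f_{n+1}$ is
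the fiber of $L^f_{n+1}\to L^f_n$.

\begin{Kthm}
Let $n\ge1$. Let $L$ be a Lubin--Tate theory of height $n$ with finite residue
field, or let $L=L_{T(n)}R$ with $R$ regular of height at most $n$ and of finite
type. Then
\[ I_\Z M^f_{n+1}K(L)\simeq L_{T(n+1)}K(L). \]
\end{Kthm}

The strategy is that of Heard and Stojanoska \cite{HS}. Duality turns homotopy
orbits into homotopy fixed points, so it passes through fixed points when the
Tate spectrum vanishes. For the conjugation action on $KU$ the vanishing comes
from the nilpotence of an Euler class. One must then decide whether the dual has
acquired a twist, by trying to lift a generator equivariantly.

For $\THH(R)$ the Tate spectrum does not vanish. However, modulo a finite
complex, the Tate spectrum \emph{of the Tate spectrum} does, and the Euler class
of the circle is nilpotent on $\THH(R)^{tC_p}$. We show that this suffices to
define a dual cyclotomic spectrum. Its underlying spectrum is dual to the fiber
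of the Frobenius. For regular $R$ that dual is free of rank one over $\THH(R)$,
and a comparison with the residue field shows that it carries no twist.

Section \ref{sec:background} fixes the class of rings, and Section
\ref{sec:meaning} explains the arithmetic content of the theorem. Section
\ref{sec:norm} constructs the dual of a cyclotomic spectrum. Sections
\ref{sec:coeff} to \ref{sec:fiber} verify the hypotheses of that construction
for $\THH(R)$ and compute the underlying module of the dual. The main theorem is
proved in Section \ref{sec:dual} and applied to $K$-theory in Section
\ref{sec:K}.

\begin{rem}
Ausoni and Rognes phrase their conjecture in terms of a Galois or motivic
cohomology, and in \cite{AR2} for a fraction field of $\ell$. We prove duality
for the spectra $\TC$ and $K$ themselves. We do not treat fraction fields, or
compatibility with the motivic filtration of \cite{HRW}.

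Several ingredients have earlier sources. The Gorenstein property of $\THH$, and
its proof by moving the coefficients to the residue field, are due to Greenlees
\cite{Gr}, using a lemma of Dundas and the framework of \cite{DGI}. Controlling
$\TC$ by the Segal conjecture and a vanishing statement for the canonical map is
the method of \cite{HW}. The square \eqref{eq:square} is reminiscent of the
Lagrangian form of Tate duality in \cite{Bh}. We also recall that Devalapurkar,
Hahn, Rognes and their collaborators have spoken of work in progress on duality
in this setting. We have seen no written account, and there may be overlap.
\end{rem}

\section*{Conventions}
We fix a prime $p$, and all spectra are $p$-local. Mapping spectra are written
$\Hom$. The circle group is $\T$ and its standard representation is $\lambda$.
For a spectrum $Z$ with $\T$-action, $tZ$ denotes $Z^{tC_p}$, on which $\T$ acts
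through $\T\cong\T/C_p$. Following \cite{NS}, a cyclotomic spectrum is a
$\T$-spectrum $Z$ with an equivariant map $\varphi\colon Z\to tZ$, and $\TC(Z)$
is the $p$-completed equalizer of
$\varphi,\can\colon Z^{h\T}\rightrightarrows(tZ)^{h\T}$. We write $\Gamma Z$ for
the fiber of $\varphi$. The letter $V$ always denotes a finite complex.

\section{Background on Anderson duality and regular rings}\label{sec:background}

The Brown--Comenetz dual $IZ=\Hom(Z,I)$ satisfies
$\pi_iIZ=\Hom(\pi_{-i}Z,\Q/\Z)$. The Anderson dual $I_\Z Z$ is the fiber of
$I_\Q Z\to IZ$, so $I_\Z Z\simeq\Sigma^{-1}IZ$ if $Z$ is rationally trivial.

For $m\ge0$ we have $C^f_mZ=C^f_m\mathbb S\otimes Z$, and $C^f_m\mathbb S$ is a
filtered colimit of finite complexes of type greater than $m$. If $V$ has type
$m+1$, then $C^f_m$ and $V\otimes-$ invert the same maps. We call these maps
$V$-equivalences. If $Z$ is bounded above and rationally trivial, then
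$C^f_mZ\simeq Z$.

\begin{definition}\label{def:regular}
Let $n\ge0$. A connective $\E_3$-ring $R$ is \emph{regular of height at most $n$}
if the following hold.
\begin{enumerate}
\item The ring $\pi_0R$ is complete, Noetherian and local, with maximal ideal
$\mathfrak m$ and finite residue field $k$ of characteristic $p$. Each $\pi_iR$
is a finitely generated $\pi_0R$-module.
\item The reduced quotient $\bar R$ of $\pi_0R/p$ is a power series ring
$k[[x_1,\dots,x_r]]$, and it is perfect as an $R$-module.
\item The spectrum $V\otimes R$ is bounded for $V$ of type $n+1$.
\end{enumerate}
We say that $R$ is of \emph{finite type} if $r=0$.
\end{definition}

For such a ring $k$ is a perfect $R$-module. If $V$ has type greater than $n$,
then $V\otimes R$ lies in the thick subcategory generated by $\bar R$, because
its finitely many homotopy groups have finite filtrations by finitely generated
$\bar R$-modules.

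\begin{example}
Finite fields, rings of integers in $p$-adic fields, and $\F_q[[x]]$ are regular
of height at most $0$. The $p$-completions of $ku$, $\ell$ and the
$\E_3$-rings $BP\langle n\rangle$ of \cite{HW} are regular of finite type, since
$\F_p$ is the quotient by a finite regular sequence. The same holds for $ko$ and
$tmf$. Their homotopy rings are polynomial at large primes, and at the remaining
primes a finite complex turns them into $ku$, $tmf_1(3)$ or $tmf_1(2)$
\cite{Ma}.

Let $E$ be a Lubin--Tate theory of height $n$ with finite residue field. Then
$R=\tau_{\ge0}E$ is regular of height at most $n$, with $\bar R=R/(p,u)$ and
$x_i=u_i$. Condition (3) holds because $V\otimes E=0$ and $E/R$ is bounded above.
\end{example}

From now on $R$ is regular of height at most $n$, and we lift the $x_i$ to
$\pi_0R$. For $J\subset\{1,\dots,r\}$ put $x_J=\prod_{i\in J}x_i$. Let $K_x$ be
the total fiber of the cube $J\mapsto R[x_J^{-1}]$. Put
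\[ A=\THH(R),\qquad B=\THH(k), \]
and let $M$ be the total fiber of the cube $J\mapsto\THH(R[x_J^{-1}])$. This is a
bounded below cyclotomic $A$-module with underlying module $A\otimes_RK_x$. It
equals $A$ if $R$ is of finite type. We define
\[ \TC_c(R)=C^f_{n+1}\TC(M). \]

We need two standard facts about the residue field; compare \cite{DGI}. Write
$DP=\Hom_R(P,R)$. Let $H=k\otimes_Rk$ and $H_i=\pi_iH$, and let $d$ be the largest
integer with $H_d\ne0$.

\begin{lemma}\label{lem:gorenstein}
There is an equivalence of $k$-modules $Dk\simeq\Sigma^{-d}k$. Moreover
$H_d\cong k$, and the products $H_i\times H_{d-i}\to H_d$ are perfect pairings.
\end{lemma}

\begin{proof}
The module $Dk\otimes_kH\simeq\Hom_R(k,k)$ is the $k$-linear dual of $H$.
Counting dimensions shows that $\pi_*Dk$ is one-dimensional and lies in degree
$-d$. The monoidal functor $k\otimes_R-$ carries the duality pairing
$k\otimes_RDk\to Dk\to R$ to a duality pairing
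$H\otimes_k\Sigma^{-d}H\to\Sigma^{-d}H\to k$, whose first map is the product.
\end{proof}

An $R$-module is \emph{cellular} if it lies in the localizing subcategory
generated by $k$. For $m\ge n$ the module $C^f_mK_x$ is cellular, being a colimit
of bounded modules with finite homotopy groups.

\begin{lemma}\label{lem:cellular}
Suppose that $Z$ is cellular and that $\Hom_R(k,Z)$ lies in degrees $\le b$. Then
$Z$ lies in degrees $\le b$, and $\pi_b\Hom_R(k,Z)$ is the socle of $\pi_bZ$.
\end{lemma}

\begin{proof}
A $k$-basis of $\pi_*\Hom_R(k,Z)$ gives a map $\bigoplus\Sigma^{a_i}k\to Z$ with
all $a_i\le b$. After applying $\Hom_R(k,-)$, this map is onto in homotopy and
bijective in degree $b$. So its cofiber $Z_1$ satisfies the hypotheses again, and
$Z\to Z_1$ is zero on $\pi_*\Hom_R(k,-)$. Iterate. Since $k$ is compact,
$\colim Z_j$ is a cellular module receiving no maps from $k$, and so it is zero.
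Thus $Z$ is the colimit of the fibers of $Z\to Z_j$, which lie in degrees $\le b$.
It follows that $\pi_b\Hom_R(k,Z)=\Hom_{\pi_0R}(k,\pi_bZ)$.
\end{proof}

\section{Arithmetic meaning of the duality}\label{sec:meaning}

Tate's theorem pairs the cohomology of a finite Galois module with that of its
dual. Here the role of the finite module is played by a finite complex of large
type, and that of a smooth projective variety by a smooth and proper category.
The two proofs in this section rely on Section \ref{sec:dual}. Nothing in the
later sections depends on them.

\begin{cor}\label{cor:finite}
Let $R$ be of finite type, and let $V$ have type at least $n+2$, with
Spanier--Whitehead dual $V^\vee$. Then
\[ \pi_i(V\otimes\TC(R))\times\pi_{-2-i}(V^\vee\otimes\TC(R))\longrightarrow
\pi_{-2}\TC_c(R)\xrightarrow{\ \theta\ }\Q/\Z \]
is a perfect pairing of finite groups.
\end{cor}

\begin{proof}
Tensor the equivalence of Theorem \ref{thm:main} with $V$ and with $V^\vee$. Each
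of the two groups is then the character group of the other, which forces both to
be finite.
\end{proof}

\begin{example}
Take $R=\ell^\wedge_p$ with $p\ge7$, and let $V$ be the Smith--Toda complex
$V(2)$. It is self-dual of dimension $2p^2+2p-1$. So the corollary pairs degrees
of $V(2)_*\TC(\ell)$ that add up to $2p^2+2p-3$. This is the degree of the top
class $\partial\lambda_1\lambda_2$ in the calculation of \cite{AR1}.
\end{example}

\begin{theorem}\label{thm:proper}
Suppose that $R$ is an $\E_\infty$-ring, regular of height at most $n$ and of
finite type. For every smooth and proper $R$-linear stable $\infty$-category
$\mathcal C$,
\[ IC^f_{n+1}\TC(\mathcal C)\simeq\Sigma^2\TC(\mathcal C^{\mathrm{op}}). \]
\end{theorem}

\begin{proof}
The functor $\THH$ from $R$-linear categories to cyclotomic $A$-modules is
symmetric monoidal \cite{AMN}. Hence $X=\THH(\mathcal C)$ is dualizable, with dual
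$\THH(\mathcal C^{\mathrm{op}})$. In particular it is bounded below. Proposition
\ref{prop:untwisted} and Corollary \ref{cor:modules} give, for the integer $m$
fixed in Section \ref{sec:euler},
\[ \TC(\mathcal C^{\mathrm{op}})\simeq\Hom_{\mathrm{Cyc},A}(X,\omega_A)
\simeq\Sigma^{-2}IC^f_m\TC(\mathcal C). \]
As $\TC(\mathcal C)$ is a $\TC(R)$-module, we may replace $m$ by $n+1$, exactly as
in the proof of Theorem \ref{thm:main}.
\end{proof}

\section{The norm sequence and the dual of a cyclotomic spectrum}\label{sec:norm}

For a $\T$-spectrum $Z$ put $U(Z)=(Z_{hC_p})^{h(\T/C_p)}$. The norm sequence for
$C_p$ gives a cofiber sequence
\begin{equation}\label{eq:norm}
U(Z)\longrightarrow Z^{h\T}\xrightarrow{\ \can\ }(tZ)^{h\T}
\xrightarrow{\ q\ }\Sigma U(Z).
\end{equation}
The norm for $\T/C_p$ is a map $\Sigma Z_{h\T}\to U(Z)$, and its composite to
$Z^{h\T}$ is the norm for $\T$. It is a $p$-adic equivalence if $Z$ is bounded
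below \cite[Lemma II.4.2]{NS}.

Let $a\colon S^0\to S^\lambda$ be the Euler class. We call $Z$ \emph{nilpotent} if
$a^s\otimes Z$ is equivariantly null for some $s$. Then $Z$ is a retract of
$S(s\lambda)_+\otimes Z$. So for every $\T$-spectrum $X$, the spectrum
$X\otimes Z$ lies in the thick subcategory generated by induced $\T$-spectra.
Consequently $t(X\otimes Z)=0$, and both norm maps above are equivalences for
$X\otimes Z$.

If $Z$ is cyclotomic, then $\can$ and $\varphi$ are both canonically null on
$U(\Gamma Z)$. This defines a natural map
\[ \nu\colon\Sigma\Gamma Z\to\Sigma(\Gamma Z)_{h\T}\to U(\Gamma Z)\to\TC(Z). \]

The boundary $tZ\to\Sigma Z_{hC_p}$ induces a map
$\delta\colon(tZ)_{h\T}\to\Sigma Z_{h\T}$. Hence there is a pairing
\[ (tIZ\otimes tZ)_{h\T}\to\bigl(t(IZ\otimes Z)\bigr)_{h\T}
\xrightarrow{\ \delta\ }\Sigma(IZ\otimes Z)_{h\T}\to\Sigma I. \]

\begin{lemma}\label{lem:tate}
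If $Z$ is bounded above, the adjoint map $tIZ\to\Sigma ItZ$ is an equivalence of
$\T$-spectra.
\end{lemma}

\begin{proof}
Both sides are exact in $Z$. By \cite[Lemma I.2.6]{NS}, both turn the colimit
$Z=\colim_j\tau_{\ge-j}Z$ into a limit. So we may assume that $Z$ has a single
homotopy group $N$. The claim is then the classical cup product duality between
$\hat H^i(C_p;\Hom(N,\Q/\Z))$ and $\hat H^{-1-i}(C_p;N)$.
\end{proof}

The next theorem holds for any cyclotomic spectrum $M$ that satisfies its
hypotheses.

\begin{theorem}\label{thm:cyclotomic}
Let $V$ have type $m+1\ge1$, and write $C=C^f_m$. Let $M$ be a bounded below
cyclotomic spectrum such that $C\Gamma M$ is bounded above and $V\otimes tM$ is
nilpotent. Then
\[ \omega_M=\Sigma^{-3}IC\Gamma M \]
has a cyclotomic structure for which there is an equivalence
\[ \Hom_{\mathrm{Cyc}}(X,\omega_M)\simeq\Sigma^{-2}IC\TC(X\otimes M), \]
natural in the bounded below cyclotomic spectrum $X$. The underlying map
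$X\to\omega_M$ of a functional on $C\TC(X\otimes M)$ is adjoint to its restriction
along
\[ X\otimes C\Gamma M\to C\Gamma(X\otimes M)\xrightarrow{\ \nu\ }
\Sigma^{-1}C\TC(X\otimes M). \]
\end{theorem}

\begin{proof}
Put $\Gamma=C\Gamma M$ and $N=CtM$. There is a cofiber sequence
\[ \Gamma\longrightarrow CM\longrightarrow N
\xrightarrow{\ \partial\ }\Sigma\Gamma. \]
The boundary map is defined up to a universal sign, which we fix by requiring
\eqref{eq:square} below to commute.

\emph{Step 1: the Frobenius.} The composite $t\Gamma\to t\Gamma M\to tM$ is a
$V$-equivalence, because $t(V\otimes tM)=0$. The functor $C$ fixes $\Gamma_{hC_p}$.
It also fixes $\Gamma^{hC_p}$, which is bounded above and rationally trivial.
Hence it fixes $t\Gamma$, and $t\Gamma\simeq N$. Using Lemma \ref{lem:tate}, give
$I\Gamma$ the Frobenius
\[ I\Gamma\xrightarrow{\ I\partial\ }\Sigma IN\simeq\Sigma It\Gamma
\simeq tI\Gamma. \]

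\emph{Step 2: maps into $I\Gamma$.} Write $G=X\otimes\Gamma$, $Y=X\otimes CM$ and
$N'=X\otimes N$. Let $\psi$ be the composite
\[ N'\simeq X\otimes t\Gamma\xrightarrow{\varphi\otimes1}tX\otimes t\Gamma\to tG. \]
The spectrum $\Hom_{\mathrm{Cyc}}(X,I\Gamma)$ is the equalizer of the two maps
\[ \Hom(X,I\Gamma)^{h\T}\rightrightarrows\Hom(X,tI\Gamma)^{h\T} \]
given by $f\mapsto\varphi\circ f$ and $f\mapsto tf\circ\varphi$
\cite[Proposition II.1.5]{NS}. The source is $I(G_{h\T})$ and the target is
$\Sigma I(N'_{h\T})$. The first map is dual to $\partial$. The second is dual to
$\delta\psi$, by the naturality of $\delta$ and the definition of the pairing in
Lemma \ref{lem:tate}. Therefore
\begin{equation}\label{eq:Q}
\Hom_{\mathrm{Cyc}}(X,I\Gamma)\simeq\Sigma IQ,\qquad
Q=\operatorname{coeq}\bigl(\partial,\delta\psi\colon
N'_{h\T}\rightrightarrows\Sigma G_{h\T}\bigr).
\end{equation}

\emph{Step 3: identification of $Q$.} The composite
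$Y\to N'\xrightarrow{\psi}tG\to tY$ makes $Y$ cyclotomic. The map
$Y\to X\otimes M$ is then cyclotomic, and it is a $V$-equivalence. For the rest of
this step we work up to $V$-equivalence, which all the functors involved
preserve.

Since $V\otimes N'$ is nilpotent, $tG\simeq tY$ and $U(N')\simeq N'^{\,h\T}$. Apply
the sequence of functors \eqref{eq:norm} to $G\to Y\to N'$. The corner
$(tN')^{h\T}$ of the resulting $3\times3$ diagram vanishes, so we get a pullback
square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
Y^{h\T}&\xrightarrow{\ \can\ }&(tG)^{h\T}\\[2pt]
\downarrow&&\quad\downarrow{\scriptstyle q}\\[2pt]
N'^{\,h\T}&\xrightarrow{\ \ \partial\ \ }&\Sigma U(G).
\end{array}
\end{equation}
The Frobenius on $Y^{h\T}$ is the left vertical map followed by $\psi$. Hence
$\TC(Y)$ is the equalizer of
$\partial,q\psi\colon N'^{\,h\T}\rightrightarrows\Sigma U(G)$.

The norm $\Sigma N'_{h\T}\to N'^{\,h\T}$ is an equivalence by nilpotence. The norm
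$\Sigma G_{h\T}\to U(G)$ is an equivalence, because this is so for the nilpotent
spectrum $V\otimes N'$ and for the bounded below spectrum $V\otimes Y$. These
norms identify $\partial$ with the boundary map on orbits. They identify $q\psi$
with $\delta\psi$, by naturality of the norm for the map
$N'\to tG\to\Sigma G_{hC_p}$.

Thus $\TC(X\otimes M)$ is naturally $V$-equivalent to $Q$. Since $CQ\simeq Q$, we
get $Q\simeq C\TC(X\otimes M)$. With \eqref{eq:Q} this proves the first claim.

Finally, the forgetful map to $\Hom(X,I\Gamma)^{h\T}$ is dual to
$\Sigma G_{h\T}\to Q$. Under \eqref{eq:square} this becomes the map
$U(G)\to\TC(Y)$ given by the nullhomotopies of $\can$ and $\varphi$. That map is
$U(G)\to U(\Gamma Y)\to\TC(Y)$, which proves the second claim.
\end{proof}

\begin{cor}\label{cor:modules}
The spectrum $\omega_M$ is contravariantly functorial in $M$. If $M$ is a module
over a connective cyclotomic ring $A$, then so is $\omega_M$, on the other side.
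For bounded below cyclotomic $A$-modules $X$,
\[ \Hom_{\mathrm{Cyc},A}(X,\omega_M)\simeq\Sigma^{-2}IC\TC(X\otimes_AM). \]
On underlying spectra, the induced maps and the action are dual to those on
$C\Gamma M$.
\end{cor}

\begin{proof}
Give presheaves on bounded below cyclotomic spectra the Day convolution. By the
theorem, $\omega_M$ represents the internal mapping object from $M$ to the
presheaf $\Sigma^{-2}IC\TC(-)$. The Yoneda lemma gives the functoriality and the
action. The formula follows from the bar resolution of $X$, since $\TC$ commutes
with realizations of uniformly bounded below simplicial objects. The last
statement follows from the second claim of the theorem and the naturality of
$\nu$.
\end{proof}

\section{The Frobenius with coefficients}\label{sec:coeff}

For an $\E_1$-ring $S$ and a bimodule $P$, the spectrum
$T_j(S;P)=\THH(S;P^{\otimes_Sj})$ has an action of $C_j$. The Tate diagonal
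induces a map $\varphi\colon T_1(S;P)\to T_p(S;P)^{tC_p}$. We use the following
properties, for which see \cite{LM,CLMPZ,KMN}.

\begin{enumerate}
\item[(T1)] For $P=S$ we recover $\THH(S)$, with the restricted circle action and
its Frobenius.
\item[(T2)] For an $(S,S')$-bimodule $P$ and an $(S',S)$-bimodule $P'$, there are
natural $C_j$-equivalences
$T_j(S;P\otimes_{S'}P')\simeq T_j(S';P'\otimes_SP)$, compatible with $\varphi$.
\item[(T3)] Let $S\to S'$ be a ring map with $S'$ perfect over $S$. Compatibly
with $\varphi$, the transfer $\THH(S')\to\THH(S)$ is the composite
\[ T_j(S';S')\to T_j(S';\End_S(S'))\simeq T_j(S;\Hom_S(S',S))\to T_j(S;S) \]
of the coevaluation, (T2) and the evaluation.
\end{enumerate}
The functors $T_j$, the map $\varphi$ and the equivalences (T2) are obtained by
realizing simplicial or bisimplicial objects built from tensor products and the
Tate diagonal. The latter is lax symmetric monoidal
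\cite[Proposition III.3.1]{NS}, and so all of them are.

Put
\[ T=T_1,\qquad T^t=T_p^{\,tC_p},\qquad
T^{tt}=\bigl(T_{p^2}^{\,tC_p}\bigr)^{t(C_{p^2}/C_p)}, \]
and let $\Gamma(S;P)$ be the fiber of $\varphi\colon T(S;P)\to T^t(S;P)$.

\begin{lemma}\label{lem:exact}
The functors $T$, $T^t$, $T^{tt}$ and $\Gamma$ are exact in the bimodule.
\end{lemma}

\begin{proof}
A cofiber sequence $P'\to P\to P''$ gives a finite equivariant filtration of
$T_j(S;P)$. The extreme quotients are $T_j(S;P')$ and $T_j(S;P'')$, and the others
are finite sums of spectra induced from proper subgroups of $C_j$. For $j=p$ the
Tate construction kills the induced terms. For $j=p^2$ the first Tate construction
kills them or turns them into induced $C_{p^2}/C_p$-spectra, which the second one
kills.
\end{proof}

Since $R$ is an $\E_1$-algebra in $\E_2$-rings, we may regard $R$-modules as
bimodules, and $T(R;-)$ and $T^t(R;-)$ become lax monoidal functors on
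$R$-modules. This gives natural pairings
\begin{equation}\label{eq:pairing}
T(R;P)\otimes\Gamma(R;P')\longrightarrow\Gamma(R;P\otimes_RP').
\end{equation}
For perfect $P$, exactness gives $T(R;P)\simeq A\otimes_RP$ and
$\Gamma(R;P)\simeq\Gamma A\otimes_RP$.

\begin{lemma}\label{lem:devissage}
Let $P$ lie in the thick subcategory of $R$-modules generated by $\bar R$.
\begin{enumerate}
\item $T^{tt}(R;P)=0$.
\item Each $\pi_iT(R;P)$ is a finitely generated $\pi_0R$-module.
\item For $x\in\pi_0R$, the map $T^t(R;P)[x^{-1}]\to T^t(R;P[x^{-1}])$ is an
equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
By exactness we may take $P=\bar R$. By (T2) we may replace the pair $(R;\bar R)$
by $(\bar R;\bar R\otimes_R\bar R)$. The ring $\bar R\otimes_R\bar R$ is perfect
over $\bar R$ and has $\pi_0=\bar R$. So it has finitely many nonzero homotopy
groups, and they are finitely generated symmetric bimodules. Since $\bar R$ is
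regular, they lie in the thick subcategory generated by the diagonal bimodule. It
therefore suffices to treat the pair $(\bar R;\bar R)$.

We use the description of $\THH(\F_p)$ in \cite[\S IV.4]{NS}. It is an algebra
over $\Z$ with trivial action. The Tate orbit and fixpoint lemmas
\cite[Lemmas I.2.1 and I.2.2]{NS} give $tt\Z=0$, which proves (1).

The B\"okstedt class lifts to $\mu\in\pi_2\THH(\F_p)^{h\T}$, and
$\THH(\bar R)/\mu$ is the Hochschild homology of $\bar R$ over $\F_p$. The $x_i$
form a $p$-basis, so its homotopy is the exterior algebra over $\bar R$ on the
$dx_i$. Induction on the degree proves (2).

For (3) we must commute the Tate construction with a sequential colimit of copies
of the $C_p$-equivariant $\THH(\F_p)$-module $Z=\THH(\bar R)$. The canonical map
sends $\mu$ to zero in $\pi_2t\THH(\F_p)$. Hence $Z^{tC_p}$ is naturally a retract
of $(Z/\mu)^{tC_p}$. The spectrum $Z/\mu$ is bounded above, and the Tate
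construction commutes with filtered colimits that are uniformly bounded above.
\end{proof}

\section{The double Tate spectrum and the Euler class}\label{sec:euler}

Lemma \ref{lem:devissage} concerns the subgroup $C_p$, whereas Theorem
\ref{thm:cyclotomic} asks for nilpotence with respect to $\T$. To pass between
them we compare two Euler classes. Let $\lambda'$ be the $p$-th tensor power of
$\lambda$. Its Euler class $b$ sits in a cofiber sequence
\[ (\T/C_p)_+\longrightarrow S^0\xrightarrow{\ b\ }S^{\lambda'}. \]

\begin{lemma}\label{lem:euler}
For each $e\ge1$ there are a nonzero finite complex $V_1$ and an integer $h\ge1$
such that $b^h\otimes1\colon S^0\to S^{h\lambda'}\otimes\End(V_1)$ factors
equivariantly through $a^{eh+1}$.
\end{lemma}

\begin{proof}
We need the restriction of this map to the unit sphere of $(eh+1)\lambda$ to be
null. That restriction is a composite
\[ (\mathbb{CP}^{eh})^{-h\lambda'}\longrightarrow\mathbb{CP}^{eh}_+
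\longrightarrow S^0\longrightarrow\End(V_1), \]
whose source has dimension at most $2eh$. The first arrow is a composite of $h$
maps, each inducing multiplication by $c_1(\lambda')=pc_1(\lambda)$ in cohomology.
So it has Adams filtration at least $h$.

Fix $\epsilon<1/(2e)$. For every $j$ there is a nonzero finite complex $V_1$ whose
mod $p$ cohomology is free over the subalgebra $A(j)$ of the Steenrod algebra
\cite{Mi}. The cohomology of $\End(V_1)$ is then also free. For large $j$, the
Adams $E_2$-term of $\End(V_1)$ therefore vanishes in stem $i$ above filtration
$\epsilon i+c$, for some constant $c$ \cite{MW}. Filtering by cells, a map to
$\End(V_1)$ from a finite complex of dimension at most $2eh$ is null if its
filtration exceeds $2eh\epsilon+c$. For large $h$ we have $h>2eh\epsilon+c$.
\end{proof}

\begin{prop}\label{prop:nilpotent}
There is a nonzero finite complex $V$ such that $V\otimes tZ$ is nilpotent for
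every cyclotomic $A$-module $Z$.
\end{prop}

\begin{proof}
Let $V_0$ have type $n+1$, and consider the ring $N_0=\End(V_0)\otimes tA$. By
Lemma \ref{lem:devissage}(1),
\[ \colim_e\,(S^{e\lambda}\otimes N_0)^{hC_p}\simeq tN_0
\simeq T^{tt}(R;\End(V_0)\otimes R)=0. \]
So for some $e\ge1$ the map $a^e\otimes1\colon S^0\to S^{e\lambda}\otimes N_0$ is
null $C_p$-equivariantly. It therefore factors $\T$-equivariantly through $b$.
Taking powers, $a^{eh}\otimes1$ factors through $b^h$ for every $h$.

Choose $V_1$ and $h$ as in Lemma \ref{lem:euler}, and put
$N_1=\End(V_1)\otimes N_0$. Multiplying the two factorizations gives a map
$z\colon S^{(eh+1)\lambda}\to S^{eh\lambda}\otimes N_1$ with
\[ a^{eh}\otimes1=z\circ a^{eh+1}. \]
Extend $z\circ a$ to an $N_1$-linear endomorphism $w$ of
$S^{eh\lambda}\otimes N_1$. It is null on underlying spectra, because $a$ is. So
$1-w$ is an equivalence, and it annihilates $a^{eh}\otimes1$. Hence
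$a^{eh}\otimes1$ is null, and every $N_1$-module is nilpotent. For
$V=V_0\otimes V_1$, the spectrum $V\otimes tZ$ is such a module.
\end{proof}

We fix such a $V$. After tensoring it with another finite complex, we may assume
that it has type $m+1$ with $m\ge n+1$. Write $C=C^f_m$.

\section{The fiber of the Frobenius}\label{sec:fiber}

For the residue field, $\pi_*B=k[\mu]$, and the Frobenius identifies $\pi_*tB$ with
$k[\mu^{\pm1}]$ \cite[\S IV.4]{NS}. So $\pi_*\Gamma B$ consists of one copy of $k$
in each of the degrees $-3,-5,\dots$, and the products
\begin{equation}\label{eq:bokstedt}
\pi_{2i}B\times\pi_{-3-2i}\Gamma B\longrightarrow\pi_{-3}\Gamma B
\end{equation}
are perfect pairings of $k$-vector spaces. In particular $C\Gamma B=\Gamma B$.

Restriction of scalars from $k$ to $R$ induces a transfer $B\to A$, which is a map
of cyclotomic $A$-modules. The $x_i$ act by zero on $B$, so it lifts uniquely to a
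map $\tau\colon B\to M$ of cyclotomic $A$-modules.

\begin{prop}\label{prop:socle}
The spectrum $C\Gamma M$ lies in degrees $\le-3$. The transfer $\tau$ maps
$\pi_{-3}\Gamma B$ isomorphically onto the socle of $\pi_{-3}C\Gamma M$.
\end{prop}

\begin{proof}
Localizations of $R$ are idempotent, so $\Gamma M\simeq\Gamma(R;K_x)$. Lemma
\ref{lem:devissage}(3), applied to $V\otimes R$, gives
\[ C\Gamma M\simeq\Gamma A\otimes_RCK_x. \]
This module is cellular, and its map to $\Gamma A$ is an equivalence on
$\Hom_R(k,-)$. By Lemma \ref{lem:gorenstein} and (T2),
\[ \Hom_R(k,C\Gamma M)\simeq\Gamma(R;Dk)\simeq\Gamma(k;\End_R(k))
\simeq\Sigma^{-d}\Gamma(k;H). \]

Each $H_i$ is a finite sum of copies of the diagonal $k$-bimodule. Filtering by
the homotopy groups of $H$ shows that $\Gamma(k;H)$ lies in degrees $\le d-3$, and
that its top group comes isomorphically from $H_d$. By Lemma \ref{lem:cellular},
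$C\Gamma M$ lies in degrees $\le-3$, and $\pi_{-3}\Gamma(R;Dk)$ is the socle of its
top group.

An $R$-linear map from a cellular module to $\Gamma A$ lifts uniquely to
$C\Gamma M$. So by (T3) the map induced by $\tau$ is
\[ \Gamma B\to\Gamma(k;\End_R(k))\simeq\Gamma(R;Dk)\to C\Gamma M. \]
The unit $k\to\End_R(k)\simeq\Sigma^{-d}H$ is an isomorphism on the top homotopy
group. Hence the first arrow is an isomorphism on $\pi_{-3}$.
\end{proof}

Theorem \ref{thm:cyclotomic} now applies to both $M$ and $B$. We obtain connective
$p$-complete cyclotomic $A$-modules $\omega_M$ and $\omega_B$, and an $A$-linear map
\[ \tau^*\colon\omega_M\longrightarrow\omega_B \]
which is onto on $\pi_0$.

\begin{prop}\label{prop:free}
Let $g\in\pi_0\omega_M$ have nonzero image in $\pi_0\omega_B$. Then the $A$-module
map $g\colon A\to\omega_M$ is a $p$-adic equivalence.
\end{prop}

\begin{proof}
View $g$ as a map $C\Gamma M\to\Sigma^{-3}I$. By Proposition \ref{prop:socle} it is
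nonzero on the socle of $\pi_{-3}$. We first show that $g\otimes_Rk$ is an
equivalence.

We have $A\otimes_Rk\simeq T(R;k)$ and
$\omega_M\otimes_Rk\simeq\Sigma^{-3}I\Gamma(R;Dk)$. The map between them is adjoint
to the pairing \eqref{eq:pairing}, followed by the action $k\otimes_RDk\to Dk$ and
by $g$. By Lemma \ref{lem:gorenstein} and the multiplicativity of (T2), this is the
pairing
\[ T(k;H)\otimes\Gamma(k;H)\longrightarrow\Gamma(k;H)\longrightarrow\Sigma^{d-3}I, \]
in which the last map is nonzero on $\pi_{d-3}$.

Give $H$ its Whitehead filtration, which is finite and multiplicative. Since
$\tau_{>d}H=0$, we get compatible maps
\[ T(k;\tau_{\ge i}H)\longrightarrow\Sigma^{d-3}I\Gamma(k;\tau_{\le d-i}H). \]
On the homotopy of the $i$-th graded piece, this is adjoint to
\[ (H_i\otimes_k\pi_*B)\times(H_{d-i}\otimes_k\pi_*\Gamma B)\longrightarrow
H_d\otimes_k\pi_{-3}\Gamma B\longrightarrow\Q/\Z. \]
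The first arrow is a perfect $k$-bilinear pairing, by Lemma \ref{lem:gorenstein}
and \eqref{eq:bokstedt}. The second is a nonzero character of a one-dimensional
$k$-vector space. Such a character identifies the $k$-linear dual of any finite
$k$-vector space with its character group. So $g\otimes_Rk$ is an equivalence.

Let $Z$ be the cofiber of $g$. The module $V\otimes R/(x_1,\dots,x_r)$ lies in the
thick subcategory generated by $k$, so $V\otimes Z/(x_1,\dots,x_r)=0$. Now
$V\otimes A$ is complete with respect to the $x_i$, by Lemma
\ref{lem:devissage}(2). So is $\omega_M$, being the dual of a cellular module.
Hence $V\otimes Z=0$. Since $V$ has nonzero mod $p$ homology, $Z$ has none. As $Z$
is bounded below, its $p$-completion vanishes.
\end{proof}

\section{The Anderson dual of $\TC_c(R)$}\label{sec:dual}

Proposition \ref{prop:free} identifies only the underlying module of $\omega_M$.
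Its circle action or its Frobenius could still differ from those of $A$, just as
the dual of $KU$ in \cite{HS} differs from $KU$ in its conjugation action. To
exclude this we must lift a generator to $\TC(\omega_M)$. We begin with the residue
field.

\begin{lemma}\label{lem:field}
There is a class in $\pi_0\TC(\omega_B)$ with nonzero image in $\pi_0\omega_B$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:free} for the ring $k$, the $B$-module $\omega_B$ is free
on a class of degree zero. Its homotopy is even, so the generator lifts to
$\omega_B^{h\T}$. Thus $\omega_B\simeq B$ as a $\T$-equivariant $B$-module.

It follows that $\omega_B^{h\T}$ and $(t\omega_B)^{h\T}$ are even, that both have
$\pi_0\cong W(k)$, and that $\pi_0\omega_B^{h\T}\to\pi_0\omega_B$ is reduction
modulo $p$. So $\pi_0\TC(\omega_B)$ is the kernel of an additive endomorphism of
$W(k)$.

By Theorem \ref{thm:cyclotomic}, this kernel is the character group of
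$\pi_{-2}C\TC(k)$. The homotopy of $\TC(k)$ is $\Z_p$ in degrees $0$ and $-1$
\cite{HM}, so $\pi_{-2}C\TC(k)=\Q_p/\Z_p$. The kernel is therefore nonzero. Since
$W(k)$ is torsion free and $p$-adically separated, the kernel contains an element
that is not divisible by $p$.
\end{proof}

We recall the description of $\TC$ through $\TR$, with everything $p$-completed
\cite[\S II.4]{NS}. For bounded below cyclotomic $Z$ we have
$\TR(Z)=\lim_j\TR^j(Z)$, where $\TR^1(Z)=Z$ and there are cofiber sequences
\begin{equation}\label{eq:TR}
Z_{hC_{p^j}}\longrightarrow\TR^{j+1}(Z)\longrightarrow\TR^j(Z).
\end{equation}
The functor $\TR$ is exact and lax monoidal, and it preserves connectivity. It has
a multiplicative endomorphism $F$, and $\TC$ is the fiber of $1-F$. Finally,
$\pi_0\TR(A)$ is the ring of Witt vectors $W(\pi_0R)$, on which $F$ acts as the Witt
vector Frobenius \cite{HM}.

\begin{prop}\label{prop:untwisted}
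There is a map of cyclotomic $A$-modules $A\to\omega_M$ that is a $p$-adic
equivalence.
\end{prop}

\begin{proof}
Let $\bar y\in\pi_0\TR(\omega_B)$ be the image of the class in Lemma
\ref{lem:field}, so that $F\bar y=\bar y$. The fiber of $\tau^*$ is connective, so
$\bar y$ lifts to some $y\in\pi_0\TR(\omega_M)$. Every $F^jy$ also lifts $\bar y$.
By Proposition \ref{prop:free}, the image of $F^jy$ in $\pi_0\omega_M$ is a free
generator of $\omega_M$.

Multiplication by $y$ maps the sequences \eqref{eq:TR} for $A$ to those for
$\omega_M$. On the left term it is induced by a $C_{p^j}$-equivariant map
$A\to\omega_M$ whose underlying class is the image of $F^jy$. So it is an
equivalence on each $\TR^j$, and hence on $\TR$. Thus $\pi_0\TR(\omega_M)$ is free
on $y$ over $W(\pi_0R)$. In the same way $\pi_0\TR(\omega_B)$ is free on $\bar y$
over $W(k)$.

Write $Fy=wy$ with $w\in W(\pi_0R)$. Applying $\tau^*$ shows that
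$w\in1+W(\mathfrak m)$. The $i$-th coordinate of the Witt vector Frobenius is the
$p$-th power of the $i$-th coordinate, plus $p$ times an integer polynomial with no
constant term. So $F$ maps $W(\mathfrak m^i)$ into $W(\mathfrak m^{i+1})$. Since
$\pi_0R$ is complete, the product
\[ c=\prod_{i\ge0}F^i(w) \]
converges in $1+W(\mathfrak m)$. It satisfies $F(c)w=c$, and therefore $F(cy)=cy$.

So $cy$ lifts to $\pi_0\TC(\omega_M)$. That lift defines a map of cyclotomic
$A$-modules $A\to\omega_M$. Its underlying class has the same nonzero image in
$\pi_0\omega_B$ as $\bar y$, so Proposition \ref{prop:free} applies.
\end{proof}

We will use the purity theorem in the following form \cite{LMMT,CMNN}. Let $j\ge2$
and let $S$ be a ring spectrum. Then the map
\[ K(S)\to K(L_{T(j-1)\oplus T(j)}S) \]
is a $T(j)$-equivalence. If $S$ is connective, then so is $K(S)\to\TC(S)$.

\begin{theorem}\label{thm:main}
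Let $R$ be regular of height at most $n$. There is a trace
$\theta\colon\pi_{-2}\TC_c(R)\to\Q/\Z$ whose multiplication pairing gives an
equivalence of $\TC(R)$-modules
\[ \Sigma^2\TC(R)\simeq I\TC_c(R). \]
Equivalently, the Anderson dual of $\TC_c(R)$ is $\Sigma\TC(R)$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:untwisted}, and Theorem \ref{thm:cyclotomic} with
$X=\mathbb S$, give equivalences
\[ \TC(R)\simeq\TC(\omega_M)\simeq\Sigma^{-2}IC^f_m\TC(M). \]
Let $\theta$ be the image of the unit. By the construction of the action in
Corollary \ref{cor:modules}, the composite is adjoint to
\[ \TC(R)\otimes C^f_m\TC(M)\longrightarrow C^f_m\TC(M)
\xrightarrow{\ \theta\ }\Sigma^{-2}I. \]

It remains to lower $m$. The ring $R$ is $T(j)$-acyclic for $j\ge n+1$. By purity,
$\TC(R)$ is $T(j)$-acyclic for $j\ge n+2$, and so is its module $\TC(M)$. Hence
$C^f_m\TC(M)\simeq C^f_{n+1}\TC(M)=\TC_c(R)$.
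\end{proof}

\section{Applications to $T(n+1)$-local algebraic $K$-theory}\label{sec:K}

The functor $I_\Z M^f_{n+1}\simeq\Sigma^{-1}IM^f_{n+1}$ is the $T(n+1)$-local form
of Anderson duality. It depends only on the $T(n+1)$-localization of its argument.
Its values are $T(n+1)$-local, because $M^f_{n+1}\mathbb S\otimes Z=0$ whenever $Z$
is $T(n+1)$-acyclic.

\begin{theorem}\label{thm:K}
Let $n\ge1$. Let $L$ be a Lubin--Tate theory of height $n$ with finite residue
field, or let $L=L_{T(n)}R$ with $R$ regular of height at most $n$ and of finite
type. Then
\[ I_\Z M^f_{n+1}K(L)\simeq L_{T(n+1)}K(L). \]
\end{theorem}

\begin{proof}
In the Lubin--Tate case put $R=\tau_{\ge0}L$, so that $L\simeq L_{T(n)}R$ in both
cases. Let $X=\TC(M)$. Dualize the cofiber sequence
$C^f_{n+1}X\to C^f_nX\to M^f_{n+1}X$. By Theorem \ref{thm:main} we obtain a cofiber
sequence
\[ IM^f_{n+1}X\longrightarrow IC^f_nX\longrightarrow\Sigma^2\TC(R). \]
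If $V'$ has type $n+1$, then $V'\otimes IC^f_nX\simeq I(V'^{\,\vee}\otimes X)$. This
is bounded above, because $X$ is bounded below. So the middle term is
$T(n+1)$-acyclic. The first term is $T(n+1)$-local, and therefore
\[ I_\Z M^f_{n+1}X\simeq L_{T(n+1)}\TC(R). \]

Both $R$ and $L$ are $T(n+1)$-acyclic. By purity, the maps
$\TC(R)\leftarrow K(R)\to K(L)$ are $T(n+1)$-equivalences. It remains to see that
$X\to\TC(R)$ is one as well. In the finite type case it is the identity.

In the Lubin--Tate case its cofiber is built from the spectra $\TC(R[u_J^{-1}])$
with $J$ nonempty. Each $u_i$ acts nilpotently on the homotopy of $L\otimes V''$ for
$V''$ of type $n$. So $R[u_J^{-1}]$ is $T(n)$-acyclic, and it is also
$T(n+1)$-acyclic. By purity, $\TC(R[u_J^{-1}])$ is $T(n+1)$-acyclic.
\end{proof}

Besides the Lubin--Tate theories, the theorem covers the $p$-completions of $KO$ and
of the periodic Adams summand, the spectrum $L_{K(2)}TMF$, and the completed
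Johnson--Wilson theories $L_{K(n)}BP\langle n\rangle$. Whenever $L_{T(n+1)}K(L)$ is
$K(n+1)$-local, the theorem says that its Gross--Hopkins dual is its suspension.

\begin{rem}
The trace $\theta$ depends on a choice of lift in Proposition
\ref{prop:untwisted}. Let $G$ be a finite group of automorphisms of a Lubin--Tate
theory $E$, of order divisible by $p$. We do not know whether $\theta$ can be chosen
$G$-equivariantly, and so we do not obtain Theorem \ref{thm:K} for every $E^{hG}$.
For $KO$ and $TMF$ the question is avoided, because $ko$ and $tmf$ are themselves
regular.
\end{rem}

\end{document}
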